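\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[british]{babel}
\usepackage{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\renewcommand{\Pr}{\mathbb P}
\DeclareMathOperator{\Exp}{\mathbb E}
\DeclareMathOperator{\Es}{Es}
\newcommand{\calF}{\mathcal F}
\newcommand{\calG}{\mathcal G}
\newcommand{\re}{\mathrm e}

\begin{document}

\title{Infinite light rays in the Lorentz mirror model\\ in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Each site of $\Z^d$ carries, with probability $p$, a mirror which pairs the $2d$ incident edges uniformly at random. A ray of light is deflected by the mirrors and otherwise travels straight. It is conjectured that for $d\geq 3$ and small $p$ some rays never close up. We prove this for all $d$ larger than an absolute constant, and indeed for every $p\in(0,1]$. The ray from the origin is infinite with probability at least $1-d^{-1/2}$, and, conditionally on being infinite, it converges to Brownian motion under diffusive scaling. The proof uses a renewal structure and a coupling to a process with finite memory.
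\end{abstract}

\noindent{\em Key words:} Lorentz mirror model; delocalization; renewal structure; coupling; invariance principle.

\medskip
\noindent{\em AMS Subject Classification:} 60K37 (Primary) 60K35, 82C41, 60F17 (Secondary).

\section{Introduction and main results}

A particle that moves deterministically among randomly placed scatterers is one of the basic models of transport. Since the scatterers do not move, the particle has perfect memory: whenever it comes back to a place it has seen, it meets the same obstacle. Seen from the particle, the motion is therefore a self-interacting random walk, and the question is whether the interaction can prevent diffusion.

The mirror model of Ruijgrok and Cohen~\cite{rc} is the standard lattice version of this problem; see~\cite[\S13.3]{grimmett} and~\cite{problems}. In the plane all rays are expected to be closed loops. This is known when every site carries one of the two diagonal mirrors~\cite{grimmett}, while Kozma and Sidoravicius~\cite{ks} showed that, at any density, the probability of reaching distance $n$ is at least of order $1/n$. For $d\geq3$ a folklore conjecture, recorded in~\cite{egh}, says that infinite rays exist when the density $p$ of mirrors is small. Non-localization and a central limit theorem are known for modified models in which a positive density of sites redirect the ray at random on every visit~\cite{gmv,bg}. For the mirror model itself, the strongest result we know of is that of Elboim, Gloria and Hern\'andez~\cite{egh}. They proved that for $d\geq4$ and small $p$ the ray is diffusive, and so stays open, on every time scale polynomial in $1/p$. This leaves open whether any ray is infinite. Here we show that infinite rays exist in all sufficiently high dimensions, at every density.

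We now define the model. A \emph{mirror} at a site of $\Z^d$ is a partition of the $2d$ incident edges into pairs. Fix $p\in(0,1]$ and declare each site \emph{occupied} with probability $p$ and \emph{vacant} otherwise. Occupied sites carry uniformly random mirrors, and all these choices are independent. At a vacant site each edge is paired with the opposite one. A \emph{ray} is a nearest-neighbour path that leaves each site by the edge paired with the one by which it arrived. Let $R=(R_0,R_1,\ldots)$ be the ray with $R_0=0$ and $R_1=e_1$. Either $R$ is periodic, or it uses no edge twice, in which case we call it \emph{infinite}.

\begin{theorem}\label{thm:infinite}
There is an absolute constant $d_0$ such that, for all $d\geq d_0$ and all $p\in(0,1]$,
\[ \Pr(R_t\neq 0 \text{ for all } t\geq1)\geq 1-d^{-1/2}. \]
In particular, infinite rays exist almost surely.
\end{theorem}

The second theorem describes these rays on large scales.

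\begin{theorem}\label{thm:clt}
Let $d\geq d_0$ and $p\in(0,1]$. There is $\sigma=\sigma(d,p)\in(0,\infty)$ such that, under $\Pr(\,\cdot\mid R\text{ is infinite})$, the process $(n^{-1/2}R_{\lfloor nt\rfloor})_{t\geq0}$ converges in law to $\sigma$ times a standard Brownian motion in $\R^d$.
\end{theorem}

Note that $d_0$ does not depend on $p$, so both the dilute regime of the conjecture and the fully occupied lattice are covered. The value of $d_0$ that the proof gives is very large, and we do not settle the conjecture for $3\leq d<d_0$. The limit in Theorem~\ref{thm:clt} is annealed, in the sense that it averages over the mirrors.

Our approach is similar in outline to the work of Comets, Menshikov and Wade~\cite{cmw} on walks that avoid their convex hull. They find times at which the geometry allows the walk to forget its past, and then use common randomness to couple the walk, from such a renewal onwards, to a homogeneous process. In their model a renewal can be forced from any configuration. A ray cannot be steered in this way, and we show instead that renewals are frequent by counting the places from which the ray could have escaped its past. The idea of counting such chances by a capacity is due to Elboim and Kozma~\cite{ek}, who used it for once-reinforced walk. As in~\cite{egh,ek}, we also use an induction on the time scale, a scheme that goes back to Elboim and Sly~\cite{es}. The main new ingredients are a last-exit inequality that is uniform in $p$ (Lemma~\ref{lem:exit}) and the choice of induction hypothesis. This concerns a single sequence of dependence coefficients, of the type considered in~\cite{wu}, and it improves itself because disjoint time intervals are independent.

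The paper is organized as follows. In Section~\ref{sec:prelim} we construct the ray from i.i.d.~inputs, state the key estimate, and set up the induction. Section~\ref{sec:renewal} gives the renewal structure and Section~\ref{sec:homog} the homogeneous process. In Section~\ref{sec:coupling} we couple the two processes, close the induction, and prove Theorem~\ref{thm:infinite}. Theorem~\ref{thm:clt} is proved in Section~\ref{sec:clt}. Three standard tools are stated in the Appendix.

\section{Preliminaries}\label{sec:prelim}

We reveal the mirrors as they are met, using new randomness after each discovery. Let $\omega_n$, $n\in\Z$, be i.i.d. Each consists of a Bernoulli($p$) configuration $(\omega_n(x))_{x\in\Z^d}$ of occupied sites and an independent uniform ordering of the $2d$ directions. Set $\calF_n:=\sigma(\omega_i:i<n)$.

For each $a\in\Z$ we define a walk $X^a=(X^a_n)_{n\geq a}$ with $X^a_a=0$. The walk keeps a \emph{memory} $(S,M)$. Here $S$ is the set of sites it has visited, and $M\subseteq S$ consists of the origin and the sites found to be occupied. Initially $S=M=\{0\}$. \emph{Step $n$} is the lattice path from $X^a_n$ to $X^a_{n+1}$ produced by the following rules.
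\begin{enumerate}[leftmargin=*]
\item If $n=a$, leave the origin in the first direction of the ordering in $\omega_n$. Otherwise $X^a_n$ has just been reached for the first time, by an edge $f$. Install there the mirror that pairs $f$ with the first other edge in the ordering, and pairs the remaining edges consecutively. Leave by the edge paired with $f$.
\item Go straight through sites of $S\setminus M$, and obey the mirrors at sites of $M\setminus\{0\}$. On reaching $x\notin S$, add $x$ to $S$ and inspect $\omega_n(x-X^a_n)$. If it is vacant, go straight on. If it is occupied, add $x$ to $M$ and end the step with $X^a_{n+1}=x$.
\item On reaching the origin, end the step. Such a step is called a \emph{return}. The memory is erased, and the walk continues as $X^{n+1}$.
\end{enumerate}
Up to its first return, $X^a$ has the law of a ray leaving the origin in a uniform direction, together with the states of the sites that the ray visits. During this time no edge is used twice. Indeed, the dynamics are injective on directed edges, and a ray that used an edge in both directions would have to reverse instantly somewhere in between. The law of $X^a$ is invariant under the symmetries of $\Z^d$ that fix the origin.

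Let $\Gamma^a_n$ be step $n$ of $X^a$, translated to start at the origin, and let $\Delta^a_n$ be its endpoint. These are functions of $\omega_a,\ldots,\omega_n$. The \emph{free runs} $\Gamma^n_n$ are i.i.d.~straight segments, with uniform direction and geometric length of mean $1/p$. For $n\geq1$ define
\[ \delta(n):=\Pr(\Gamma^0_n\neq\Gamma^1_n). \]
If the free runs $\Gamma^0_0,\ldots,\Gamma^n_n$ lie along distinct axes, then their concatenation is self-avoiding, and $\Gamma^j_m=\Gamma^m_m$ for all $0\leq j\leq m\leq n$. Hence
\begin{equation}\label{eq:short}
\delta(n)\leq n^2/d .
\end{equation}
Both theorems will follow from the next estimate.

\begin{proposition}\label{prop:main}
For every sufficiently large $K$ there is $d_0$ such that $\delta(n)\leq n^{-K}$ for all $n\geq1$, $d\geq d_0$ and $p\in(0,1]$.
\end{proposition}

By~\eqref{eq:short} the bound holds when $n^{K+2}\leq d$. \emph{Until the end of the induction we fix an integer $T>d^{1/(K+2)}$ and assume that $\delta(n)\leq n^{-K}$ for all $n<T$.} Our task is to prove the same bound for $n=T$.

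We use parameters $K$, $q$, $t_0$, $\lambda$, $d_0$. They are integers chosen in this order, each large in terms of its predecessors, and none depends on $p$. In particular $T$ is large in terms of $K,q,t_0,\lambda$. The letter $c$ denotes a positive absolute constant, independent of all these parameters, which may decrease from line to line. Thus a fixed power of $t$ can be absorbed into a bound $t^{-cK}$.

It is convenient to measure distances in a projection of fixed dimension, in units of $1/p$. Split the coordinates into $q$ groups, each with at least $d/(2q)$ members, and set
\[ \pi_g(x):=p\sum_{i\in\text{group }g}x_i,\qquad \|x\|:=\max_{1\leq g\leq q}|\pi_g(x)| . \]
Until Section~\ref{sec:clt}, distances, diameters and the balls $B(y,r)$ refer to this seminorm. The \emph{size} of a set of sites $A$ is $|A|:=p\,\#A$, and the size of a path is that of its set of sites. A connected set $A$ has diameter at most $|A|$. Following a tour of a spanning tree, we see that it is covered by $2|A|+1$ balls of radius $1$.

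Given $\calF_n$, the number of sites added to the memory in step $n$ is dominated by a geometric variable of mean $1/p$. Their total size is therefore dominated by one plus a unit exponential variable. Consequently, for $t\geq l\geq1$,
\begin{equation}\label{eq:volume}
\Pr(\text{the first $l$ steps of $X^a$ visit a set of size more than }5t)\leq \re^{-ct}.
\end{equation}
Our first lemma draws three conclusions from the induction hypothesis.

\begin{lemma}\label{lem:basic}
Let $t\geq t_0$.
\begin{itemize}
\item[(i)] For $0\leq n<T$, $\Pr(|\Gamma^0_n|>t)\leq t^{-cK}$.
\item[(ii)] For $0\leq j\leq m\leq T$, $\Pr(\|X^0_m-X^0_j-X^j_m\|>t)\leq t^{-cK}$.
\item[(iii)] There is $b=b(q)>0$ such that $\Pr(|\pi_g(X^0_n)|\geq b\sqrt n)\geq1/2$ for all $g$ and all $t_0\leq n\leq T$.
\end{itemize}
\end{lemma}
\begin{proof}
If $a<j\leq n$ and $\Gamma^a_n\neq\Gamma^j_n$, then $\Gamma^i_n\neq\Gamma^{i+1}_n$ for some $a\leq i<j$. Hence
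\begin{equation}\label{eq:telescope}
\Pr(\Gamma^a_n\neq\Gamma^j_n)\leq\sum_{r=n-j+1}^{n-a}\delta(r).
\end{equation}
For (i), let $l=\lfloor t/5\rfloor-1$. If $n\leq l$, use~\eqref{eq:volume}. Otherwise replace $\Gamma^0_n$ by $\Gamma^{n-l}_n$ using~\eqref{eq:telescope}, and then use~\eqref{eq:volume}.

For (ii), let $l=\lfloor t^{1/3}\rfloor$. Except with probability $\sum_{l<r<T}r\delta(r)$, the walks $X^0$ and $X^j$ have the same steps in $[j+l,m)$. By (i), after increasing $t_0$, their steps in $[j,j+l)\cap[j,m)$ have size at most $l$ except with probability $2l^{1-cK}$. The difference in (ii) is then at most $2l^2\leq t$.

For (iii), write $\xi_{l,i}=\pi_g(\Delta^{i-l}_i-\Delta^{i-l+1}_i)$, so that
\[ \pi_g(X^0_n)-\sum_{i=0}^{n-1}\pi_g(\Delta^i_i)=\sum_{l=1}^{n-1}\sum_{i=l}^{n-1}\xi_{l,i}. \]
Each $\xi_{l,i}$ is centred, by symmetry, and depends only on $\omega_{i-l},\ldots,\omega_i$. By (i) and Cauchy--Schwarz, $\Exp\xi_{l,i}^2\leq C\delta(l)^{1/2}$, where $C$ depends only on $K$ and $t_0$. So the $L^2$ norm of the double sum is at most
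\[ \sqrt{Cn}\sum_{l\geq1}(2l+1)^{1/2}\min(l^{-K},l^2/d)^{1/4}, \]
and the last series tends to $0$ as $d\to\infty$. The variables $\pi_g(\Delta^i_i)$ are i.i.d.~and symmetric, with variance at least $1/(2q)$ and third absolute moment at most $16$. By the Berry--Esseen theorem there is $b(q)>0$ such that their sum exceeds $2b\sqrt n$ in modulus with probability at least $3/4$, for $n\geq t_0$. Chebyshev's inequality completes the proof.
\end{proof}

Next we compare the walk with a sum of independent pieces. For $j<m$ let $N=\lfloor(m-j)^{1/10}\rfloor$, and choose deterministic times $j=s_0<\cdots<s_N=m$ whose gaps differ by at most one. Define
\[ V_{j,m}:=\sum_{i=0}^{N-1}X^{s_i}_{s_{i+1}}, \]
which is independent of $\calF_j$.

\begin{lemma}\label{lem:smallball}
If $t_0\leq n=m-j\leq T+1$, then $\sup_x\Pr(\|V_{j,m}-x\|\leq2n^{1/3})\leq n^{-q/30}$.
\end{lemma}
\begin{proof}
We may take $n$ large enough that Lemma~\ref{lem:basic}(iii) applies to the $N$ independent summands, by increasing $t_0$. It shows that, except with probability $q\re^{-N/8}$, for each $g$ at least $N/4$ summands have $|\pi_g|>2n^{1/3}$. The law of a summand is unchanged if all the coordinates in one group are negated. So, given the moduli of the $qN$ projections, their signs are independent and fair. Lemma~\ref{lem:erdos}, applied in each group, bounds the probability by $(4/N)^{q/2}+q\re^{-N/8}$.
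\end{proof}

\begin{lemma}\label{lem:hit}
Let $t_0\leq n<T$, and let $Q$ be a union of $J$ balls of radius $1$. Step $n$ of $X^0$ comes within distance $2n^{1/4}$ of $Q$ with probability at most $n^{-cK}+Jn^{-q/30}$. Moreover,
\begin{equation}\label{eq:return}
\Pr(\text{one of the first $T$ steps of $X^0$ is a return})\leq d^{-1/2}.
\end{equation}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:basic}(ii) with $t=n^{1/10}$ on each interval $[s_i,s_{i+1}]$, and then Lemma~\ref{lem:basic}(i). Except with probability $n^{-cK}$, both $\|X^0_n-V_{0,n}\|$ and $|\Gamma^0_n|$ are at most $n^{1/5}$. The first claim now follows from Lemma~\ref{lem:smallball}. For~\eqref{eq:return}, the first $\lfloor d^{1/5}\rfloor$ free runs lie along distinct axes except with probability $d^{-3/5}$. For the later steps, sum the first claim with $Q=B(0,1)$.
\end{proof}

\section{Renewal structure}\label{sec:renewal}

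From now on we use the scales
\[ \theta:=10^{-5},\qquad L:=\lfloor T^\theta\rfloor,\qquad W:=L^{10}. \]
An \emph{obstacle} is a pair $O=(S,M)$ of finite sets with $M\subseteq S$. A translated walk $y+X^j$ \emph{makes contact} with $O$ when, after leaving $y$, it visits a site of $M$, or a site of $S$ that it finds to be occupied. Thus passing straight through a site of $S\setminus M$ is not a contact. This distinction is what makes our estimates uniform in $p$. Define
\[ \Es_O(y):=\Pr(y+X^0\text{ makes no return and no contact with $O$ in its first $W$ steps}). \]
This can only decrease when $S$ and $M$ are enlarged. The next lemma says that a walk which makes no contact with its past has forgotten it.

\begin{lemma}\label{lem:renewal}
Suppose that $X^a$ makes no return before step $j>a$, and let $O=(S,M)$ be its memory at time $j$. If $X^a_j+X^j$ makes no contact with $O$ in steps $j,\ldots,m$, then $\Gamma^a_n=\Gamma^j_n$ for $j\leq n\leq m$.
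\end{lemma}
\begin{proof}
The two walks leave $X^a_j$ by the same edge, unless $X^j$ goes back along the edge by which $X^a$ arrived. In that case it runs along sites of $S$ until it either finds one of them occupied or reaches $M$, and both are contacts. After the first edge, the walks go straight through the sites of $S\setminus M$ that they meet, and they avoid $M$, which contains both starting points. At all other sites they read the same inputs and install the same mirrors.
\end{proof}

To show that such renewals occur, we need a lower bound on the total escape probability from a set. It comes from a last-exit decomposition. The decomposition is available because, in a fixed configuration of mirrors, every final segment of a ray is itself a ray.

\begin{lemma}\label{lem:exit}
Let $O=(S,M)$ be an obstacle and $U\subseteq U'\subseteq S$. Let $h(y)$ be the probability that, during its first $2W$ steps, $y+X^0$ makes no return, makes no contact outside $U'$, and makes no contact after the end of its first $W$ steps. Then
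\[ p\sum_{y\in U}h(y)\leq(W+1)\sum_{z\in U'}\bigl(p+\1\{z\in M\}\bigr)\Es_O(z). \]
\end{lemma}
\begin{proof}
Sample a configuration of the mirror model on all of $\Z^d$. Call a site \emph{active} if it belongs to $M$ or is an occupied site of $S$. A step of a ray ends when the ray reaches a new occupied site, and contacts are visits to active sites.

A directed edge leaving $y\in U$ is a \emph{source} if $y$ is occupied and the ray starting with this edge has the properties that define $h(y)$. A directed edge leaving $z\in U'$ is an \emph{exit} if $z$ is active and its ray has the properties that define $\Es_O(z)$. In both cases the ray does not return, so these properties are independent of the state of its starting site. The expected number of sources is therefore $2d$ times the left-hand side of the inequality. The expected number of exits is at most $2d$ times the sum on the right.

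Map each source to the edge by which its ray leaves the last active site visited in its first $W$ steps, counting $y$ itself. After this edge the ray meets at least $W$ distinct occupied sites without visiting an active one. So the image is an exit.

Now fix an exit. The pieces of ray leading to it from its preimages are nested, since the dynamics are injective. The longest piece visits at most $W+1$ distinct occupied sites, and every preimage starts at one of them. Different preimages start at different sites, because the ray from a source does not return. So there are at most $W+1$ preimages, and the lemma follows on taking expectations.
\end{proof}

We apply this to the chances of renewal that a given walk $X^a$ has had. Consider a step $n$ of $X^a$ up to and including its first return. Call the step \emph{successful} if it is not a return and $X^a_{n+1}+X^{n+1}$ makes no contact in its first $W$ steps with $O_{n+1}$, the memory of $X^a$ at time $n+1$. For a site $z$ first visited in step $n$, let $O(z)$ be what $O_{n+1}$ would be if $z$ were found to be occupied. Define
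\begin{equation}\label{eq:eta}
\eta_n:=\Es_{O_{n+1}}(X^a_{n+1})\1\{\text{step $n$ is not a return}\}+p\sum_{z\text{ first visited in step }n}\Es_{O(z)}(z).
\end{equation}
After the first return we set $\eta_n=0$, and no step is successful.

\begin{lemma}\label{lem:attempts}
With probability at least $1-T^{-2K}$ the following holds for all $0\leq a\leq T$. We have $\eta_n\leq2L$ for $a\leq n\leq T$, and $\sum_{n\in I}\eta_n\leq5W^2$ for every interval $I\subseteq[a,T]$ that contains no successful step.
\end{lemma}
\begin{proof}
Let $w_n$ be the conditional probability, given $\calF_n$, that step $n$ is successful. The first term of~\eqref{eq:eta} has conditional mean $w_n$, since $X^{n+1}$ is independent of $\calF_{n+1}$. So does the second, since each new site is occupied with probability $p$, independently of what has been seen. Also $\eta_n$ is at most one plus the size of the set of new sites, so $\Pr(\eta_n>2L)\leq\re^{-L}$.

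Fix $a$ and $I$. The success of step $n$ is $\calF_{n+W+1}$-measurable. Apply the first bound of Lemma~\ref{lem:mart} along each residue class modulo $W+1$. Except with probability $(W+1)\re^{-L}$, either $I$ contains a successful step or $\sum_Iw_n\leq(W+1)L$. The second bound, applied to $\min(\eta_n/(2L),1)$, gives
\[ \sum_{n\in I}\min(\eta_n,2L)\leq4\sum_{n\in I}w_n+2L^2 \]
except with probability $\re^{-L}$. A union bound over $a$, $n$ and $I$ finishes the proof.
\end{proof}

\section{A homogeneous process}\label{sec:homog}

The process with which we compare the ray remembers only $L$ steps. Its steps are
\[ \Lambda_n:=\Gamma^{n-L}_n,\qquad n\in\Z, \]
and we write $Z_n$ for the starting point of step $n$ when they are concatenated with $Z_0=0$. The sequence $(\Lambda_n)$ is stationary and has finite range of dependence.

Call an interval $[u,v]\subseteq[1,T]$ \emph{bad} if $v-u\geq L$ and $\Gamma^u_v\neq\Gamma^{u+1}_v$. The induction hypothesis is not strong enough to rule out bad intervals with the probability that we need. It does, however, bound their number.

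\begin{lemma}\label{lem:epochs}
Let $k:=8/\theta$. With probability at least $1-T^{-2K}$, we can delete fewer than $k$ integers from $[1,T]$ so that none of the remaining intervals contains a bad interval.
\end{lemma}
\begin{proof}
Whether $[u,v]$ is bad depends only on $\omega_u,\ldots,\omega_v$, and it is bad with probability at most $L^{-K}$. So $k$ disjoint bad intervals exist with probability at most $(T^2L^{-K})^k\leq T^{-2K}$. A finite family of intervals with no $k$ disjoint members can be met by $k-1$ points.
\end{proof}

We call the remaining intervals \emph{epochs}; there are at most $k$ of them. By definition,
\begin{equation}\label{eq:epoch}
\Gamma^j_n=\Lambda_n\quad\text{whenever $j$ and $n$ lie in the same epoch and }n\geq j+L .
\end{equation}

After the end of an epoch the ray might run back alongside its earlier path. To exclude this, we locate the places where the path of $Z$ is crowded. Let $\mu_i$ be the least integer $l\in[\lambda,W)$ such that, for all $n$ with $|n-i|<W$,
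\begin{equation}\label{eq:mu}
|\Lambda_n|\leq\max(l,|n-i|)^{1/5},\qquad\text{and}\qquad \|Z_n-Z_i\|\geq|n-i|^{1/4}\ \text{ if }|n-i|\geq l .
\end{equation}
If there is no such $l$, set $\mu_i=W$. Call $i$ \emph{regular} if $\mu_i=\lambda$ and the steps $\Lambda_n$, $|n-i|\leq\lambda$, are straight segments along distinct axes. Call $n$ \emph{clear} if $|n-i|>\mu_i^{13}$ for every irregular $i$.

\begin{lemma}\label{lem:clear}
With probability at least $1-T^{-2K}$, every interval of $W^{14}$ integers in $[0,T]$ contains a clear time.
\end{lemma}
\begin{proof}
We first show that $\Pr(\mu_i>l)\leq l^{-cK}$ for $\lambda\leq l<W$. The first condition in~\eqref{eq:mu} is handled by Lemma~\ref{lem:basic}(i) and a sum over $n$. For the second, put $a=i-W-L$. By~\eqref{eq:telescope}, $\Lambda_n=\Gamma^a_n$ for all $|n-i|<W$, except with probability $W^{-cK}$. For $u<v$ in this range with $v-u\geq\lambda$, Lemma~\ref{lem:basic}(ii) and Lemma~\ref{lem:hit} give
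\[ \Pr\bigl(\|X^a_v-X^a_u\|<(v-u)^{1/4}\bigr)\leq(v-u)^{-cK}. \]
Summing over the pairs $\{u,v\}=\{i,n\}$ with $|n-i|\geq l$ proves the claim.

By~\eqref{eq:telescope}, $\Pr(\Lambda_n\neq\Gamma^n_n)\leq\sum_r\min(r^{-K},r^2/d)$, which tends to $0$ as $d\to\infty$. Hence $i$ is irregular with probability at most $\lambda^{-cK}$. Summing over $i$, we find that $n$ is clear with probability at least $1/2$. Since $\mu_i\leq W$, this event depends only on the $\omega_m$ with $|m-n|\leq2W^{13}$. So an interval of length $W^{14}$ has no clear time with probability at most $2^{-W/6}$.
\end{proof}

\section{Coupling the processes}\label{sec:coupling}

All the walks $X^a$, and the process $Z$, are built from the same inputs. We show that under this coupling they almost always take the same steps. Let $\calG$ be the event that the conclusions of Lemmas~\ref{lem:attempts}, \ref{lem:epochs} and~\ref{lem:clear} hold, together with the following.
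\begin{itemize}[leftmargin=3em]
\item[(G1)] $|\Gamma^a_n|\leq6L$ whenever $-L\leq a\leq n\leq\min(a+L,T)$. For $0\leq a\leq T$, steps $a,\ldots,T$ of $X^a$ visit a set of size at most $6T$.
\item[(G2)] For $0\leq a\leq j$ and $j+W\leq m\leq T+1$, the point $X^a_j+V_{j,m}$ is at distance more than $(m-j)^{1/3}$ from every site visited by $X^a$ up to time $j$.
\item[(G3)] For $0\leq a\leq T$, if $I\subseteq[a,T]$ is an interval of at least $L$ steps of $X^a$ with no return, then the sites added to the memory during $I$ have total size at least $\#I/6$.
\item[(G4)] For $0\leq a\leq T$, the walk $X^a$ makes at most $L$ returns before step $T$.
\end{itemize}
Taking $a=j$ in (G2) gives $\|V_{j,m}\|>(m-j)^{1/3}$.

\begin{lemma}\label{lem:good}
We have $\Pr(\calG)\geq1-T^{-K}$.
\end{lemma}
\begin{proof}
It suffices to show that each of (G1)--(G4) fails with probability at most $T^{-2K}$. For (G1) use~\eqref{eq:volume}. For (G2), the visited set is $\calF_j$-measurable, and if it has size at most $6T$ it is covered by $13T$ unit balls. Lemma~\ref{lem:smallball} then bounds the failure probability by $13T(T+2)^3W^{-q/30}$, in addition to that of~\eqref{eq:volume}. This is small enough because $q$ is large in terms of $K$. For (G3), given $\calF_n$, step $n$ ends at a new occupied site after adding a set of size less than $1/2$ with probability at most $1/2$. Now apply the Azuma--Hoeffding inequality. For (G4), the walk starts afresh after each return, so~\eqref{eq:return} gives the bound $(T+1)2^{-L}$.
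\end{proof}

The main result of this section is deterministic. We postpone its proof until we have seen how it is used.

\begin{proposition}\label{prop:coupling}
Suppose that $\calG$ occurs. Let $0\leq a\leq m\leq T$, and suppose that none of steps $a,\ldots,m-1$ of $X^a$ is a return. Then each of steps $a,\ldots,m$ has diameter at most $W^{29}$, and $\Gamma^a_n=\Lambda_n$ for all but at most $W^{120}$ values of $n\in[a,m]$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
By Lemma~\ref{lem:good} it is enough to show that $\Gamma^0_T=\Gamma^1_T$ on $\calG$. Apply Proposition~\ref{prop:coupling} between successive returns, using (G4). For each $0\leq a\leq T$, all steps of $X^a$ up to step $T$ have diameter at most $W^{29}$, and at most $W^{121}$ of them differ from those of $Z$. Hence
\[ \|X^a_m-X^a_i-(Z_m-Z_i)\|\leq W^{151}\qquad(0\leq a\leq i\leq m\leq T+1). \]
The same bound applies to each summand of $V_{i,m}$. So $X^a_m-X^a_i$ is within $2(m-i)^{1/10}W^{151}$ of $V_{i,m}$. Since $W^{151}\leq T^{0.02}$, (G2) now gives $\|X^a_m-X^a_i\|\geq T^{1/6}/2$ when $m-i\geq T^{1/2}$. Therefore
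\begin{equation}\label{eq:disjoint}
\text{steps $i$ and $m\leq T$ of $X^a$ have no site in common if }m-i\geq T^{1/2}.
\end{equation}
In particular a return occurs, if at all, within $T^{1/2}$ steps of the start or of the previous return. By (G4), neither $X^0$ nor $X^1$ makes a return in $[T/4,T]$.

There is an interval in $[T/2,T]$ of length at least $2T^{1/2}$ on which both $X^0$ and $X^1$ take the steps of $Z$. Suppose that $n\leq T$ and that the two walks have taken the same steps throughout the $\lfloor2T^{1/2}\rfloor$ steps before $n$. Translate them so that their positions at time $n$ coincide, and run step $n$ of both for as long as they agree. By~\eqref{eq:disjoint}, any earlier visit by either walk to the current site took place within the last $T^{1/2}$ steps. So the site is either new to both walks, or was first visited by both at the same moment and by the same edge. In each case they assign it the same state and the same mirror, and they continue to agree. Thus $\Gamma^0_n=\Gamma^1_n$, and by induction $\Gamma^0_T=\Gamma^1_T$.
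\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:infinite}]
By Proposition~\ref{prop:main}, the bound~\eqref{eq:return} holds for every $T$. So a ray leaving the origin in a uniform direction never returns with probability at least $1-d^{-1/2}$. By symmetry the same is true of $R$. The existence of an infinite ray is a translation-invariant event of positive probability, and hence has probability one.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:coupling}]
Write $X=X^a$. Let $O=(S,M)$ be its memory at the end of step $m$, before any erasure. By (G1) and~\eqref{eq:epoch}, every walk started within an epoch takes steps of size at most $6L$ until the epoch ends. Two such walks take the same steps once both have run for $L$ steps. So, if $j\leq i<n$ all lie in one epoch and $n-i\geq W$, then
\begin{equation}\label{eq:blocks}
\|X^j_n-X^j_i-V_{i,n}\|\leq12L^2(n-i)^{1/10}\leq\tfrac12(n-i)^{1/3}.
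\end{equation}

\medskip\noindent\emph{Step 1: a renewal lasts until the end of its epoch.}
For each epoch, let $I$ be its intersection with $[a,m-1]$. If $I$ contains a successful step, let $j-1$ be the first, and call $P:=I\cap[j+W^{10},\infty)$ a \emph{stretch}. The steps in stretches are \emph{coupled}, and the other steps in $[a,m]$ are \emph{loose}. There are at most $k$ stretches, so the loose steps form at most $k+1$ intervals.

Consider a non-empty stretch $P$. By~\eqref{eq:blocks} and (G2), for $n\in I$ with $n\geq j+W$, step $n$ of $X_j+X^j$ is at distance at least $\frac12(n-j)^{1/3}-6L>0$ from all sites visited by $X$ up to time $j$. The first $W$ steps make no contact because step $j-1$ is successful. Lemma~\ref{lem:renewal} and~\eqref{eq:epoch} now show that $\Gamma^a_n=\Gamma^j_n=\Lambda_n$ for $n\in P$. The same distance bound shows that
\begin{equation}\label{eq:apart}
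\text{steps in different stretches are at distance at least }5W^3 .
\end{equation}
By~\eqref{eq:blocks} and (G2) again, $\|X_n-X_i\|\geq|n-i|^{1/4}$ for $i,n\in P$ with $|n-i|\geq W$. Since $6L\leq W^{1/5}$, combining this with~\eqref{eq:mu} gives, for all $i,n\in P$,
\begin{equation}\label{eq:stretch}
|\Lambda_n|\leq\max(\mu_i,|n-i|)^{1/5},\qquad \|X_n-X_i\|\geq|n-i|^{1/4}\ \text{ if }|n-i|\geq\mu_i .
\end{equation}
It remains to bound the diameter and the number of the loose steps.

\medskip\noindent\emph{Step 2: the loose steps offered few chances of escape.}
Let $S_{\rm c}$ be the set of sites on coupled steps. Let $S_\ell$ consist of the origin and the sites first visited in loose steps, so that $S=S_{\rm c}\cup S_\ell$. The loose steps consist of at most $k$ intervals with no successful step, and at most $2kW^{10}$ other steps. By Lemma~\ref{lem:attempts} and the monotonicity of $\Es$,
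\begin{equation}\label{eq:budget}
\sum_{z\in S_\ell}\bigl(p+\1\{z\in M\}\bigr)\Es_O(z)\leq2+\sum_{n\text{ loose}}\eta_n\leq W^{11}.
\end{equation}
We will apply Lemma~\ref{lem:exit} twice to $O$, regarded as a fixed obstacle. Probabilities in the rest of the proof refer to an independent \emph{test walk}, a copy of $y+X^0$ run for $2W$ steps. The set $S$ is covered by $13T$ unit balls. So Lemma~\ref{lem:hit} shows that, for every $y$,
\begin{equation}\label{eq:leave}
\Pr(\text{the test walk makes a return, or a contact after its first $W$ steps})\leq1/4 .
\end{equation}

\medskip\noindent\emph{Step 3: the coupled steps are easy to avoid from most sites.}
Call a site $y$ \emph{shaded} if $\|y-X_i\|\leq\mu_i^3$ for some irregular coupled $i$. We claim that
\begin{equation}\label{eq:avoid}
\Pr(\text{the test walk visits }S_{\rm c})\leq1/4\qquad\text{if $y\notin S_{\rm c}$ is not shaded.}
\end{equation}
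Fix such a $y$, a stretch $P$, and $r\geq\lambda$. Suppose that step $i\in P$ meets $B(y,r)$. If $i$ is irregular, then $\mu_i^3<r+\mu_i^{1/5}$, which forces $r>\lambda^2$. Whether or not $i$ is regular, $\mu_i\leq r$. If step $n\in P$ also meets $B(y,r)$ and $|n-i|\geq r$, then~\eqref{eq:stretch} gives $|n-i|^{1/4}\leq3r+|n-i|^{1/5}$, and so $|n-i|\leq r^5$. Thus at most $3r^5$ steps of $P$ meet $B(y,r)$, each has size at most $r$, and all are regular if $r\leq\lambda^2$.

Consider step $n\geq\lambda$ of the test walk. By Lemma~\ref{lem:basic}(i) it lies in $B(y,2n^2)$ except with probability $n^{-cK}$. The steps of $P$ that meet this ball are covered by $n^{13}$ unit balls. By Lemma~\ref{lem:hit}, the probability that some step $n\geq\lambda$ meets a step of $P$ is at most $\lambda^{-cK}$.

Except with probability $\lambda^2/d+\lambda^{-cK}$, the first $\lambda$ steps of the test walk are free runs along distinct axes and stay in $B(y,\lambda^2)$. The steps of $P$ meeting this ball lie on at most $3\lambda^{10}$ axis-parallel lines. To hit such a line that does not contain $y$, the test walk must use a prescribed axis. To hit a line through $y$ at a site other than $y$, its first run must be along that line. So each line is hit in this way with probability at most $\lambda/d$. Summing over the lines and the $k$ stretches gives~\eqref{eq:avoid}.

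Let $U$ be the set of unshaded sites of $S\setminus S_{\rm c}$, and take $U'=S_\ell$ in Lemma~\ref{lem:exit}. By~\eqref{eq:leave} and~\eqref{eq:avoid}, $h\geq1/2$ on $U$. Then~\eqref{eq:budget} gives
\begin{equation}\label{eq:U}
|U|\leq2(W+1)W^{11}\leq W^{13}.
\end{equation}

\medskip\noindent\emph{Step 4: the loose steps do not travel far.}
Say that irregular coupled indices $i$ and $n$ are \emph{linked} if $\|X_i-X_n\|\leq4\max(\mu_i,\mu_n)^3$. By~\eqref{eq:apart} they then lie in the same stretch, and by~\eqref{eq:stretch} we have $|i-n|\leq\max(\mu_i,\mu_n)^{13}$. So there is no clear time between them. By Lemma~\ref{lem:clear}, any chain of linked indices lies in an interval of length $W^{14}$. It follows that a lattice path, each of whose sites is within distance $\mu_i^3+2$ of $X_i$ for some irregular coupled $i$, has diameter at most $6LW^{14}+3W^3\leq W^{15}$. Hence every lattice path of larger diameter contains a site $x$ such that no site of $B(x,2)$ is shaded.

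Next we check that an edge joining two unshaded sites of $S_{\rm c}$ belongs to a coupled step. The two sites lie on steps $i$ and $n$ of the same stretch, by~\eqref{eq:apart}. The index $i$ is regular, since otherwise all sites of step $i$ would be shaded. By~\eqref{eq:stretch} and the adjacency of the two sites, $|n-i|<\lambda$. The steps from $i$ to $n$ are therefore segments along distinct axes. Two sites of such a path are adjacent only if they are consecutive on it, which proves the assertion. Since $X$ uses no edge twice, every edge of a loose step with both ends unshaded has an end in $U$.

Now consider the path formed by one interval of loose steps, and suppose that it reaches distance $\rho$ from its starting point. Whenever $0\leq s<\lfloor\rho/(4W^{15})\rfloor$, it crosses the annulus with radii $4sW^{15}$ and $(4s+2)W^{15}$ about that point. The crossing contains a site $x$ as above. Follow the path from $x$, in either direction, until it leaves $B(x,1)$, and erase loops. We obtain a self-avoiding path in $B(x,2)$ with at least $1/p$ edges, each having an end in $U$. Thus $|U\cap B(x,2)|\geq1/2$. These balls are disjoint for different $s$. By~\eqref{eq:U} we conclude that $\lfloor\rho/(4W^{15})\rfloor\leq2W^{13}$. So the path formed by each interval of loose steps has diameter at most $W^{29}$.

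\medskip\noindent\emph{Step 5: there are few loose steps.}
Apply Lemma~\ref{lem:exit} again, now with $U=S_\ell$ and with $U'$ the set of sites of $S$ within distance $W^2$ of a loose step. By Lemma~\ref{lem:basic}(i), with probability at least $3/4$ the first $W$ steps of the test walk all have size at most $W$. With~\eqref{eq:leave} this gives $h\geq1/2$ on $S_\ell$.

By Step~4 and~\eqref{eq:stretch}, at most $17k(k+1)W^{116}$ coupled steps meet $U'$. The sites first visited in any one of them contribute at most $6L+1$ to the sum in Lemma~\ref{lem:exit}. The sites of $S_\ell$ contribute at most $W^{11}$, by~\eqref{eq:budget}. Hence $|S_\ell|\leq W^{118}$. By (G3), each interval of loose steps has at most $6W^{118}+L+1$ members, so there are at most $W^{120}$ loose steps in all.
\end{proof}

\section{The diffusive limit}\label{sec:clt}

With the induction complete, the estimates of Section~\ref{sec:prelim} hold for all $T$. We can therefore send the starting time of the walk to $-\infty$.

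\begin{proof}[Proof of Theorem~\ref{thm:clt}]
We have $\sum_r r\delta(r)<\infty$. By~\eqref{eq:telescope} and the Borel--Cantelli lemma, the limit $\Gamma_n:=\lim_{a\to-\infty}\Gamma^a_n$ exists a.s., and for each fixed $a$ we have $\Gamma^a_n=\Gamma_n$ for all large $n$. The sequence $(\Gamma_n)$ is stationary and ergodic. By Lemma~\ref{lem:basic}(i), the number of sites of $\Gamma_n$ has a finite fourth moment. This number bounds the Euclidean diameter of $\Gamma_n$, and $d$ times it bounds the number of edges $\tau_n$.

Let $\Delta_n$ be the endpoint of $\Gamma_n$. For $n\geq0$, the vector $\Delta^0_n$ is centred and independent of $\calF_0$. So, in the Euclidean $L^2$ norm,
\[ \bigl\|\Exp[\Delta_n\mid\calF_0]\bigr\|_{L^2}\leq\|\Delta_n-\Delta^0_n\|_{L^2}\leq C(d,p)\Bigl(\sum_{r>n}\delta(r)\Bigr)^{1/4}, \]
which is summable. By Lemma~\ref{lem:fclt}, $n^{-1/2}X^0_{\lfloor nt\rfloor}$ converges to a Brownian motion. Its covariance matrix is invariant under the lattice symmetries, so it equals $s^2$ times the identity. Lemma~\ref{lem:basic}(iii) shows that $s>0$.

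Let $\xi$ be the lattice path obtained by concatenating the steps of $X^0$, parametrized by the number of edges. A.s., $n^{-1}\sum_{i<n}\tau_i\to\Exp\tau_0\in[1,\infty)$, and the largest diameter among the first $n$ steps is $o(\sqrt n)$. So $\xi$ satisfies the invariance principle with $\sigma^2=s^2/\Exp\tau_0$.

For each $m$, the walks $X^0$ and $X^m$ differ in only finitely many steps, and $X^m$ is independent of $\calF_m$. The same limit therefore holds under any probability measure that has an $\calF_m$-measurable density with respect to $\Pr$. By approximation in $L^1$, it holds under every law that is absolutely continuous with respect to the law of $\xi$.

Finally, let $R^v$ be the ray leaving the origin in direction $v$. For every measurable set of paths $A$,
\[ \sum_v\Pr(R^v\in A,\ R^v\text{ never returns to }0)\leq2d\,\Pr(\xi\in A). \]
If $R$ is infinite, it visits the origin finitely often, and after its last visit it coincides with some $R^v$ that never returns. Given that $R$ is infinite, the law of this final part is thus absolutely continuous with respect to the law of $\xi$. The finite initial part does not affect the limit.
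\end{proof}

\appendix
\section{Auxiliary results}

The first result is Erd\H{o}s's bound~\cite{erdos} for the Littlewood--Offord problem.

\begin{lemma}\label{lem:erdos}
Suppose that at least $N$ of the real numbers $x_1,\ldots,x_n$ exceed $r>0$ in modulus. With independent fair signs, $\sum_i\pm x_i$ lies in any given interval of length $2r$ with probability at most $2^{-N}\binom{N}{\lfloor N/2\rfloor}\leq N^{-1/2}$.
\end{lemma}

The next was used in Lemma~\ref{lem:attempts}.

\begin{lemma}\label{lem:mart}
Let $(\mathcal H_n)$ be a filtration, let $x_n\in[0,1]$ be $\mathcal H_{n+1}$-measurable, and put $y_n=\Exp[x_n\mid\mathcal H_n]$. For a finite interval $I$ and $t>0$,
\[ \Pr\Bigl(\sum_Ix_n=0,\ \sum_Iy_n\geq t\Bigr)\leq\re^{-t},\qquad \Pr\Bigl(\sum_Ix_n\geq2\sum_Iy_n+t\Bigr)\leq\re^{-t}. \]
\end{lemma}
\begin{proof}
The partial products of $(1-x_n)\re^{y_n}$ and of $\re^{x_n-2y_n}$ are non-negative supermartingales, since $(1-y)\re^y\leq1$ and $\re^x\leq1+2x$ on $[0,1]$. Apply Markov's inequality.
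\end{proof}

The last is a form of Gordin's theorem~\cite{gordin}; see also~\cite[\S\S18--19]{bill}.

\begin{lemma}\label{lem:fclt}
Let $\Delta_n=f(\omega_n,\omega_{n-1},\ldots)\in\R^d$ be square-integrable, and suppose that $\sum_{n\geq0}\|\Exp[\Delta_n\mid\calF_0]\|_{L^2}<\infty$. Then $n^{-1/2}\sum_{0\leq i<nt}\Delta_i$ converges in law, as a process in $t$, to a centred and possibly degenerate Brownian motion.
\end{lemma}
\begin{proof}
The sequence $g_n=\sum_{i\geq n}\Exp[\Delta_i\mid\calF_n]$ is stationary and square-integrable, so $n^{-1/2}\max_{i\leq n}|g_i|\to0$ a.s. The vectors $\Delta_n+g_{n+1}-g_n$ are stationary, ergodic, square-integrable martingale differences, and the martingale invariance principle applies to them.
\end{proof}

\end{document}
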